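\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\kb}{\overline{k}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Artin's conjecture for forms of degree thirteen over $p$-adic fields with large residue field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a form of degree $13$ in more than $169$ variables over a $p$-adic field has a non-trivial zero as soon as the residue field has at least $2\cdot 10^{21}$ elements. There is no condition on $p$ or on the ramification. The minimization method of Birch, Lewis and Laxton gives results of this kind in degrees $5$, $7$ and $11$, but it breaks down when the degree is a sum of composite numbers, and $13$ is the first prime for which this happens. We minimize over a larger class of models, in which quadratic forms as well as linear forms may be divided by the uniformizer. A volume estimate shows that a minimal model exists. Its special fiber has a factorial coordinate ring, and factoring the reduced form in this ring produces a zero to which Hensel's lemma applies.
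\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\mathbb{Q}_p$, with ring of integers $\Oo$, uniformizer $\pi$, and residue field $k$ of cardinality $q$. We normalize the absolute value by $|\pi|=q^{-1}$. A basic question about $K$ is how many variables a form of given degree can have without acquiring a zero.

\begin{defn}[anisotropic form]
A homogeneous polynomial $F\in K[x_1,\dots,x_n]$ is {\bf anisotropic} if $F(x)\ne 0$ for every non-zero $x\in K^n$.
\end{defn}

For every $d$ there are anisotropic forms of degree $d$ in $d^2$ variables, and Artin conjectured that there are none in more variables. This is classical for $d=2$ and is a theorem of Lewis \cite{Lew52} for $d=3$. The analogue over $\mathbb{F}_q((t))$ holds in all degrees \cite{Lan52}. Terjanian \cite{Ter66} disproved the conjecture by a quartic form over $\mathbb{Q}_2$. On the other hand, Ax and Kochen \cite{AK65} proved it when $p$ is large in terms of $d$ and $[K:\mathbb{Q}_p]$. For $K=\mathbb{Q}_p$, Brown \cite{Bro78} showed that it suffices to have
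\begin{equation}\label{eq:brown}
p>2^{2^{2^{2^{2^{d^{11^{4d}}}}}}}.
\end{equation}
These theorems leave two questions open. One is how far the bound can be lowered; this is problem (3) in the introduction of \cite{HB10a}. The other is whether it is enough for $q$, rather than $p$, to be large.

Both questions have good answers in three further degrees, through the minimization method of Birch and Lewis \cite{BL59} and Laxton and Lewis \cite{LL65}. One makes a linear change of variables so that $F$ is as non-degenerate as possible modulo $\pi$, finds a non-singular zero of the reduction, and lifts it. In this way the conjecture is known for $d=5$ and $q>9$ (Dumke \cite{Dum13}, after \cite{LY96} and \cite{HB10a}), for $d=7$ and $q>883$, and for $d=11$ and $q>8053$ (Wooley \cite{Woo08}).

As Heath-Brown explains in \cite{HB10c}, the method cannot go further. If $d$ is a sum of composite numbers, the reduction may be a product of proper powers of non-linear forms, and then all its zeros are singular. The only positive integers that are not such sums are $1,2,3,5,7$ and $11$. For $d=13=4+9$ we know of no bound in the literature better than \eqref{eq:brown}, and of none that applies to a fixed small $p$. Our main result gives a bound for this degree which depends on $q$ alone.

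\begin{thm}\label{thm:main}
Let $K$ be a $p$-adic field whose residue field has $q\ge 2\cdot 10^{21}$ elements. Then every form of degree $13$ over $K$ in at least $170$ variables has a non-trivial zero over $K$.
\end{thm}

\begin{rem}
The number $170$ is best possible (\S\ref{sec:sharp}). We do not expect the bound on $q$ to be close to the truth; it comes from a single application of an explicit Lang--Weil estimate. The theorem says nothing about smaller residue fields, and the proof does not reach degree $17$ (\S\ref{sec:limits}).
\end{rem}

Since $2^{71}>2\cdot 10^{21}$, we obtain a statement valid for every $p$.

\begin{cor}
A form of degree $13$ in at least $170$ variables over any $p$-adic field has a non-trivial zero in every finite extension of residue degree at least $71$.
\end{cor}

The classical method works with a lattice of linear forms. We add a lattice of quadratic forms. Concretely, we introduce variables $z_i=\pi^{-b_i}G_i(x)$ of weight two, where the $G_i$ are quadratic forms, and we reduce $F$ modulo $\pi$ on the intersection of the quadrics $\overline G_i=0$. The difficulty is that such an intersection need not have unique factorization. We deal with it by means of a height in which dividing a quadratic form by $\pi$ costs $13/2$ times as much as dividing a linear form. This cost is low enough that two quadratic forms may be divided whenever $F$ gains a factor $\pi$. It is also high enough that the quadrics of a model of least height cut out a factorial variety.

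Several ingredients have precedents. Minimal models of hypersurfaces are treated by Koll\'ar \cite{Kol97}, and those of weighted complete intersections by Abban, Fedorchuk and Krylov \cite{AFK19}. A variable of weight two is the standard way to treat a plane quartic whose reduction is a double conic; see \cite{LLLR18}. Our stability condition, and the count of singular points by Gauss sums and rank loci, follow Heath-Brown's work on systems of quadratic forms \cite{HB10b}. The descent in Lemma \ref{lem:weights} is Kempf's uniqueness argument \cite{Kem78}, used as in Derksen's theory of $G$-stable rank \cite{Der22}. That forms of high strength define factorial complete intersections is a principle of Ananyan and Hochster \cite{AH20}; we need a version for quadrics with small explicit constants.

\section{Models defined by linear and quadratic forms}

Setting variables equal to zero, we may assume in Theorem \ref{thm:main} that $n=170$. From now on $F$ is a non-zero form of degree $13$ on $K^n$.

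\subsection{Models and their heights}

Let $S_e$ be the space of forms of degree $e$ on $K^n$. If $A$ and $B$ are $\Oo$-modules of forms, $AB$ denotes the $\Oo$-module generated by the products of their elements. We fix the Haar measure on $K^n$ for which $\vol(\Oo^n)=1$.

\begin{defn}
A {\bf model} of $F$ is a triple $(\Lambda,M,j)$, consisting of $\Oo$-lattices $\Lambda\subset S_1$ and $M\subset S_2$ and an integer $j$, such that
\[
\Lambda^2\subset M,\qquad \pi^{-j}F\in\Lambda M^6 .
\]
We attach to it the integers $a,\ell,s$ given by
\[
q^{-a}=\vol\{x\mid \Lambda(x)\subset\Oo\},\quad
\ell=\operatorname{length}(M/\Lambda^2),\quad
s=\dim_k M/(\Lambda^2+\pi M),
\]
and the {\bf height}
\[
\Phi=a+\frac{13}{2}\,\ell-\frac{170}{13}\,j\ \in\ \frac1{26}\mathbb{Z}.
\]
\end{defn}

Models exist: take any $\Lambda$, let $M=\Lambda^2$, and let $j$ be sufficiently negative.

Given a model, we use a basis $x_1,\dots,x_n$ of $\Lambda$ as coordinates. By the theory of elementary divisors, $\Lambda^2$ has a basis $G_1,G_2,\dots$ such that the forms $\pi^{-b_i}G_i$ are a basis of $M$, where $b_i\ge1$ for $i\le s$ and $b_i=0$ for $i>s$. Thus $\ell=b_1+\dots+b_s$.

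We grade $\Oo[x,z]=\Oo[x_1,\dots,x_n,z_1,\dots,z_s]$ by $\deg x_i=1$ and $\deg z_i=2$. The substitution
\begin{equation}\label{eq:subst}
z_i=\pi^{-b_i}G_i(x)\qquad(1\le i\le s)
\end{equation}
maps its part of degree $2m$ onto $M^m$ and its part of degree $2m+1$ onto $\Lambda M^m$. We can therefore choose $H\in\Oo[x,z]$, homogeneous of degree $13$, which \eqref{eq:subst} takes to $\pi^{-j}F$. Writing a bar for reduction modulo $\pi$, we put
\[
W=k\overline G_1+\dots+k\overline G_s\subset k[x]_2,\qquad R=k[x,z]/(W).
\]
Then $W=(\Lambda^2\cap\pi M)/\pi\Lambda^2$ and $\dim W=s$. The image of $H$ in the graded ring $R$ is also denoted by $\overline H$.

\subsection{Three modifications of a model}

\begin{lem}\label{lem:moves}
Let $(\Lambda,M,j)$ be a model, with the notation above.
\begin{enumerate}
\item[a)] Let $A\subset k[x]_1$ be a subspace of dimension $c$, and put $r=\dim(W\cap A\,k[x]_1)$. Then there is a model with
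\[
a'=a+c,\qquad \ell'\le\ell-r,\qquad j'=j .
\]
If $\overline H\in AR$, we may take $j'=j+1$ instead.
\item[b)] If $\overline H\in h_1R+h_2R$ with $h_1,h_2\in R_2$, there is a model with $a'=a$, $\ell'\le\ell+2$ and $j'=j+1$.
\item[c)] There is a model with $a'=a$, $\ell'=\ell-s$ and $j'=j-6$.
\end{enumerate}
\end{lem}

\begin{proof}
a) Lift a basis of $A$ to $L_1,\dots,L_c\in\Lambda$, and put
\[
\Lambda'=\Lambda+\sum_i\Oo\,\pi^{-1}L_i,\qquad M'=M+\Lambda'^2 .
\]
Then $(\Lambda',M',j)$ is a model with $a'=a+c$, and $M'/\Lambda'^2\simeq M/(M\cap\Lambda'^2)$. Suppose that $G\in\Lambda^2\cap\pi M$ reduces into $A\,k[x]_1$. Then $G\in\sum L_i\Lambda+\pi\Lambda^2$, so that $\pi^{-1}G\in M\cap\Lambda'^2$. The classes of these elements $\pi^{-1}G$ in $\pi^{-1}\Lambda^2/\Lambda^2$ form a space of dimension $r$. Hence $\ell'\le\ell-r$.

If $\overline H\in AR$, we can write
\[
H=\sum_{i\le c}L_iC_i+\sum_{i\le s}G_iD_i+\pi E,
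\]
where $C_i,D_i,E\in\Oo[x,z]$ are homogeneous of degrees $12$, $11$, $13$. We make the substitution \eqref{eq:subst}. Since $L_i\in\pi\Lambda'$, and $G_i\in\pi M$ for $i\le s$, we get $\pi^{-j}F\in\pi\Lambda'M'^6$.

b) Lift the $h_i$ to elements of degree $2$ of $\Oo[x,z]$, and let $m_1,m_2\in M$ be their images under \eqref{eq:subst}. Put $M'=M+\Oo\pi^{-1}m_1+\Oo\pi^{-1}m_2$, so that $M'/M$ has length at most $2$. As in a),
\[
\pi^{-j}F\in m_1\Lambda M^5+m_2\Lambda M^5+\pi\Lambda M^6\subset\pi\Lambda M'^6 .
\]

c) Put $M'=\Lambda^2+\pi M$. Then $M/M'$ has length $s$, and $\pi^6M^6\subset M'^6$.
\end{proof}

\begin{defn}
A space $W\subset k[x]_2$ is {\bf stable} if
\begin{equation}\label{eq:stable}
\dim A\ \ge\ \frac{13}{2}\,\dim\bigl(W\cap A\,k[x]_1\bigr)
\end{equation}
for every subspace $A\subset k[x]_1$. A model is {\bf reduced} if $s\le12$ and its space $W$ is stable.
\end{defn}

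\begin{cor}\label{cor:reduced}
For every model which is not reduced there is a reduced model of strictly smaller height.
\end{cor}

\begin{proof}
If \eqref{eq:stable} fails for $A$, then $r\ge 1$ in Lemma \ref{lem:moves} a), and that modification changes $\Phi$ by at most $c-\frac{13}{2}r<0$. If $s\ge13$, then c) changes $\Phi$ by $-\frac{13}{2}s+6\cdot\frac{170}{13}<0$. In both cases $\ell$ decreases strictly. Since $\ell\ge0$, we reach a reduced model in finitely many steps.
\end{proof}

\section{Unique factorization on stable intersections of quadrics}

In this section $k$ is a finite field of any characteristic, $W\subset k[x]_2$ is a stable space of dimension $s$, and $W_{\kb}=W\otimes_k\kb$.

\subsection{Stability over the algebraic closure}

Condition \eqref{eq:stable} involves only subspaces defined over $k$. We first derive from it an inequality over $\kb$, at the price of a factor $2$.

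\begin{lem}\label{lem:weights}
Let $y_1,\dots,y_n$ be a basis of $\kb[x]_1$ and $Q_1,\dots,Q_s$ a basis of $W_{\kb}$. Let $w_1,\dots,w_n$ and $u_1,\dots,u_s$ be non-negative real numbers such that
\begin{equation}\label{eq:adm}
u_i\le w_\alpha+w_\beta\quad\text{whenever the monomial $y_\alpha y_\beta$ occurs in $Q_i$.}
\end{equation}
Then $\sum w_\alpha\ge\frac{13}{4}\sum u_i$.
\end{lem}

\begin{proof}
The weights define decreasing filtrations, indexed by $\theta\in\mathbb{R}$,
\[
A^\theta=\langle y_\alpha\mid w_\alpha\ge\theta\rangle,\qquad
W^\theta=\langle Q_i\mid u_i\ge\theta\rangle .
\]
Condition \eqref{eq:adm} says that $W^\theta\subset\sum_\eta A^\eta A^{\theta-\eta}$ for all $\theta$. It therefore depends only on the pair of filtrations, and not on the adapted bases. We call such a pair admissible, and consider on admissible pairs the function
\[
\Psi=\frac{13}{4}\sum u_i-\sum w_\alpha-\sum u_i^2-\sum w_\alpha^2 .
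\]
We shall show that $\Psi\le0$. Applied to small positive multiples of the given weights, this proves the lemma.

For fixed bases the admissible weights form a closed convex cone, determined by the sets of monomials occurring in the $Q_i$. Only finitely many cones arise, and $\Psi\to-\infty$ at infinity. So $\Psi$ attains its maximum.

The maximizing pair is unique. Indeed, any two filtrations of a finite dimensional vector space have a common adapted basis. Two maximizing pairs can thus be written in the same bases, and their weights must agree because $\Psi$ is strictly concave on the corresponding cone.

The group $\operatorname{Gal}(\kb/k)$ permutes the admissible pairs and preserves $\Psi$. Hence the spaces $A^\theta$ and $W^\theta$ of the maximizing pair are defined over $k$. A monomial of weight at least $\theta$ has a factor of weight at least $\theta/2$, so $W^\theta\subset A^{\theta/2}\,\kb[x]_1$. By \eqref{eq:stable},
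\[
\dim A^{\theta/2}\ge\frac{13}{2}\dim W^\theta .
\]
Integrating over $\theta>0$ we get $2\sum w_\alpha\ge\frac{13}{2}\sum u_i$. So the maximum of $\Psi$ is at most $0$.
\end{proof}

For a quadratic form $\lambda$ let
\[
B_\lambda(x,y)=\lambda(x+y)-\lambda(x)-\lambda(y)
\]
be its polar form, and let $N_\lambda$ be the radical of $B_\lambda$. Thus $N_\lambda$ is the set of points where $d\lambda$ vanishes. A quadratic form over $\kb$ whose polar form is zero is the square of a linear form, and this linear form is zero unless the characteristic is $2$.

\begin{lem}\label{lem:tangent}
Let $\lambda\in W_{\kb}$ be non-zero, let $U\subset N_\lambda$ be a subspace of codimension $c$ in $\kb^n$, and put
\[
T_U=\{\nu\in W_{\kb}\mid B_\nu(U,U)=0\}.
\]
Then $1\le\dim T_U\le\frac{4}{11}c-1$.
\end{lem}

\begin{proof}
Clearly $\lambda\in T_U$. Let $t=\dim T_U$, and choose a basis $Q_1,\dots,Q_s$ of $W_{\kb}$ such that $Q_1=\lambda$ and $Q_1,\dots,Q_t$ span $T_U$. Let $A$ be the space of linear forms vanishing on $U$; it has dimension $c$.

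Choose a complement $U'$ of $U$. Since $U\subset N_\lambda$, we have $\lambda(u+u')=\lambda(u)+\lambda(u')$ for $u\in U$ and $u'\in U'$, and $\lambda|_U$ is a square. Hence $Q_1\in l_1^2+A\cdot A$ for some linear form $l_1$. For $2\le i\le t$ the restriction $Q_i|_U$ is a square, so $Q_i\in l_i^2+A\,\kb[x]_1$ for some linear form $l_i$.

Take a basis of $\kb[x]_1$ adapted to the flag
\[
A+\kb\, l_1\ \subset\ A+\kb\, l_1+\dots+\kb\, l_t\ \subset\ \kb[x]_1,
\]
and give the basis vectors of the three successive steps the weights $1$, $\frac12$ and $0$. Put $u_1=2$, $u_2=\dots=u_t=1$, and $u_i=0$ for $i>t$. Then \eqref{eq:adm} holds, and
\[
\sum w_\alpha\le c+1+\frac{t-1}{2},\qquad\sum u_i=t+1 .
\]
Lemma \ref{lem:weights} gives $c+\frac12(t+1)\ge\frac{13}{4}(t+1)$, which is the assertion.
\end{proof}

\subsection{The dimension of the singular locus}

Let $Y\subset\mathbb{A}^n$ be the scheme defined by $W$. Let $\Sigma\subset Y$ be the closed set where the Jacobian matrix of a basis of $W$ has rank less than $s$.

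\begin{prop}\label{prop:sing}
We have $\dim\Sigma\le n-s-4$.
\end{prop}

\begin{proof}
We count points over a finite extension $k'$ of $k$, with $q'$ elements. All implied constants depend only on $n$ and $s$. We have
\[
\Sigma(k')=\bigcup_\lambda\,(Y\cap N_\lambda)(k'),
\]
where $\lambda$ runs over the non-zero elements of $W_{k'}$ up to scalars.

Recall that the Zariski tangent space to the variety of matrices of rank at most $\rho$, at a matrix of rank $\rho$, consists of the matrices taking its kernel into its image. Consequently, let $N\subset\kb^n$ be a subspace, and suppose that $B_\mu|_N$ has rank $\rho$ and radical $U$. Then the locus of all $\nu\in W_{\kb}$ for which $B_\nu|_N$ has rank at most $\rho$ has dimension at most $\dim T_U$ at the point $\mu$. These loci have bounded degree by B\'ezout's inequality. So a bound $D$ for the dimension at all points of rank exactly $\rho$ gives the bound $O(q'^D)$ for the number of such points over $k'$.

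First take $N=\kb^n$. If $\lambda\ne0$ and $B_\lambda$ has rank $\rho$, Lemma \ref{lem:tangent} with $U=N_\lambda$ gives $1\le\dim T_U\le\frac{4}{11}\rho-1$. In particular $\rho\ge6$. It also follows that the number of such $\lambda\in W_{k'}$, up to scalars, is
\begin{equation}\label{eq:lambda}
O\bigl(q'^{\,4\rho/11-2}\bigr).
\end{equation}

Now fix one such $\lambda$, take $N=N_\lambda$, and let $\psi$ be a non-trivial additive character of $k'$. Then
\[
\#(Y\cap N)(k')=q'^{-s}\sum_{\mu\in W_{k'}}\ \sum_{x\in N(k')}\psi(\mu(x)).
\]
Suppose that $B_\mu|_N$ has rank $\sigma$. Squaring the absolute value of the inner sum, we see that this absolute value is at most $q'^{\,n-\rho-\sigma/2}$. The radical of $B_\mu|_N$ lies in $N_\lambda$ and has codimension $\rho+\sigma$ in $\kb^n$. By Lemma \ref{lem:tangent}, the number of such $\mu$ is $O(q'^{\,4(\rho+\sigma)/11-1})$. Since $\frac4{11}<\frac12$, the resulting bound is largest for $\sigma=0$, and
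\begin{equation}\label{eq:kernel}
\#(Y\cap N_\lambda)(k')=O\bigl(q'^{\,n-s-1-7\rho/11}\bigr).
\end{equation}

The product of \eqref{eq:lambda} and \eqref{eq:kernel} is $O(q'^{\,n-s-3-3\rho/11})$. Summing over $\rho\ge6$ we obtain $\#\Sigma(k')=O(q'^{\,n-s-4})$. As this holds for every $k'$, the proposition follows from the Lang--Weil estimate.
\end{proof}

\subsection{A consequence of Grothendieck's theorem}

A Noetherian local ring which is a complete intersection, and whose localizations at all primes of height at most $3$ are factorial, is itself factorial (\cite{SGA2}, XI, Corollaire 3.14). Also, if a normal domain is finitely generated and positively graded over a field, its divisor class group is that of its localization at the irrelevant maximal ideal (\cite{Fos73}, Corollary 10.3).

\begin{cor}\label{cor:ufd}
The ring $\kb[x]/(W)$ is a factorial domain of dimension $n-s$, and $Y\ne\Sigma$.
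\end{cor}

\begin{proof}
Every irreducible component of $Y_{\kb}$ has dimension at least $n-s$. By Proposition \ref{prop:sing} it is not contained in $\Sigma$, and so it has dimension exactly $n-s$. Thus $Y_{\kb}$ is a complete intersection which is regular in codimension at most $3$. By Grothendieck's theorem its local rings are factorial, and in particular normal. Being a cone, $Y_{\kb}$ is connected, hence integral. Its class group is that of its local ring at the origin, which is trivial.
\end{proof}

\section{Proof of Artin's conjecture in degree thirteen for large $q$}

We now assume that $q\ge2\cdot10^{21}$.

\subsection{Non-singular points over the residue field}

We use two results of Cafure and Matera \cite{CM06}. An affine $k$-variety of dimension $r$ and degree $\delta$ has at most $\delta q^r$ rational points (Lemma 2.1 there). If $Z$ is a geometrically irreducible affine $k$-variety of dimension $r>0$ and degree $\delta$, and if $q>2(r+1)\delta^2$, then (Theorem 7.1 there)
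\begin{equation}\label{eq:LW}
\bigl|\#Z(k)-q^r\bigr|\le(\delta-1)(\delta-2)q^{r-1/2}+5\delta^{13/3}q^{r-1}.
\end{equation}

\begin{lem}\label{lem:point}
Let $f_1,\dots,f_m\in k[X_1,\dots,X_N]$, where $m\le13$ and $m<N\le182$. Suppose that all of them have degree at most $2$, except possibly one, which has degree at most $13$. Suppose that their zero locus has a geometrically irreducible component $Z$, defined over $k$, on which the Jacobian matrix has generic rank $m$. Then the $f_i$ have a common zero in $k^N$ at which the Jacobian matrix has rank $m$.
\end{lem}

\begin{proof}
The variety $Z$ has dimension $r=N-m$. By B\'ezout's inequality its degree is at most $\delta_0=13\cdot2^{12}$. Some $m\times m$ minor of the Jacobian matrix does not vanish identically on $Z$. This minor has degree at most $24$, so it has at most $24\delta_0q^{r-1}$ zeros in $Z(k)$. The hypothesis of \eqref{eq:LW} is satisfied, and it is therefore enough to check that
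\[
\delta_0^2\,q^{-1/2}+\bigl(5\delta_0^{13/3}+24\delta_0\bigr)q^{-1}<1 .
\]
We have $\delta_0^2<3\cdot10^9$ and $5\delta_0^{13/3}+24\delta_0<1.6\cdot10^{21}$. So the left side is less than $0.1+0.8$.
\end{proof}

\subsection{A lower bound for the height}

In the classical method an invariant of $F$ shows that the minimization terminates. Here this role is played by the volume of the set where $F$ is small.

\begin{prop}\label{prop:min}
If $F$ is anisotropic, it has a model of least height, and every such model is reduced.
\end{prop}

\begin{proof}
Heights lie in $\frac1{26}\mathbb{Z}$. By Corollary \ref{cor:reduced} it suffices to show that the heights of reduced models are bounded below.

Let $\|\cdot\|$ be the maximum norm in the original coordinates. As $F$ has no zero on the compact unit sphere, there is a constant $C_0>0$ such that $|F(x)|\ge C_0\|x\|^{13}$ for all $x$. Hence there is a constant $C$ with
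\begin{equation}\label{eq:upper}
\vol\{x\mid |F(x)|\le q^{-j}\}\le q^{\,C-170j/13}\qquad(j\in\mathbb{Z}).
\end{equation}

Let $(\Lambda,M,j)$ be a reduced model, and put
\[
\Omega=\{x\in K^n\mid\Lambda(x)\subset\Oo,\ M(x)\subset\Oo\}.
\]
Since $\pi^{-j}F\in\Lambda M^6$, we have $|F|\le q^{-j}$ on $\Omega$. In the coordinates of the model, in which $\Oo^n$ has volume $q^{-a}$,
\[
\Omega=\{x\in\Oo^n\mid G_i(x)\in\pi^{b_i}\Oo\ \text{ for }1\le i\le s\}.
\]
By Corollary \ref{cor:ufd} and Lemma \ref{lem:point}, the forms $\overline G_1,\dots,\overline G_s$ have a common zero $\xi\in k^n$ at which their differentials are independent. (For $s=0$ take any $\xi$.) After renumbering the coordinates, the map
\[
x\longmapsto(G_1(x),\dots,G_s(x),x_{s+1},\dots,x_n)
\]
has a unit as its Jacobian determinant on the residue class of $\xi$. By Hensel's lemma it is a measure preserving bijection of this class onto the product of $(\pi\Oo)^s$ with a residue class of $\Oo^{n-s}$. Therefore
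\[
\vol(\Omega)\ge q^{-a}\,q^{-(b_1+\dots+b_s)}\,q^{-(n-s)}\ge q^{-a-\ell-n}.
\]
Comparing with \eqref{eq:upper} we find that $\Phi\ge a+\ell-\frac{170}{13}j\ge-n-C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Suppose that $F$ is anisotropic, and fix a model of least height. It is reduced by Proposition \ref{prop:min}. The ring $R_{\kb}=R\otimes_k\kb$ is a polynomial ring over $\kb[x]/(W)$, so it is a factorial domain by Corollary \ref{cor:ufd}. Moreover $\overline H\ne0$ in $R$, since otherwise Lemma \ref{lem:moves} a) with $A=0$ would lower the height.

We factor $\overline H$ in $R_{\kb}$. Its prime factors are homogeneous, and $\operatorname{Gal}(\kb/k)$ permutes them up to scalars. Suppose that the $i$-th orbit consists of $f_i$ primes, each of degree $e_i$ and each occurring with multiplicity $\mu_i$. Then
\begin{equation}\label{eq:13}
\sum_if_i\mu_ie_i=13 .
\end{equation}
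The primes of the $i$-th orbit span a Galois stable subspace of $(R_{\kb})_{e_i}$ of dimension at most $f_i$. This subspace is defined over $k$, and $R_{\kb}$ is faithfully flat over $R$. Hence
\begin{equation}\label{eq:ideal}
\text{$\overline H$ lies in an ideal of $R$ generated by at most $f_i$ elements of $R_{e_i}$.}
\end{equation}
We consider three cases.

\medskip
{\sl Case (a): $f_i\mu_i=1$ for some $i$.} The scheme
\[
V=\{\overline G_1=\dots=\overline G_s=\overline H=0\}\subset\mathbb{A}^{n+s}
\]
has pure codimension $s+1$. The $i$-th orbit gives a geometrically irreducible component $Z$ of $V$, defined over $k$, along which $V$ is generically reduced. Since $k$ is perfect, $V$ is smooth at the generic point of $Z$, and the Jacobian matrix of its $s+1$ equations has rank $s+1$ there. As $s\le12$, Lemma \ref{lem:point} gives a point $(\xi,\zeta)\in V(k)$ at which this rank is $s+1$.

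We have $\xi\ne0$. Indeed, if $s\ge1$ then $d\overline G_1$ vanishes where $x=0$, while if $s=0$ then $d\overline H$ vanishes at the origin. By Hensel's lemma $(\xi,\zeta)$ lifts to a solution $(x,z)\in\Oo^{n+s}$ of
\[
G_i(x)-\pi^{b_i}z_i=0\quad(1\le i\le s),\qquad H(x,z)=0 .
\]
Then $x\ne0$ and $F(x)=\pi^jH(x,z)=0$, contrary to our assumption.

\medskip
{\sl Case (b): $e_i=1$ for some $i$.} We have $f_i\le13$ and $R_1=k[x]_1$. By \eqref{eq:ideal} and Lemma \ref{lem:moves} a), there is a model of height
\[
\Phi'\le\Phi+13-\frac{170}{13}<\Phi ,
\]
which is impossible.

\medskip
{\sl Case (c): $f_i\mu_i\ge2$ and $e_i\ge2$ for all $i$.} Now every term of \eqref{eq:13} is composite. One of them is odd, so it equals $9$, and the only other term equals $4$. For this term $e_i=2$ and $f_i\le2$. By \eqref{eq:ideal} and Lemma \ref{lem:moves} b), there is a model of height
\[
\Phi'\le\Phi+2\cdot\frac{13}{2}-\frac{170}{13}<\Phi ,
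\]
which is again impossible.

\medskip
The three cases are exhaustive. So $F$ has a non-trivial zero. \qed

\section{Examples}

\subsection{Forms in $169$ variables}\label{sec:sharp}

There is a central division algebra of dimension $13^2$ over every $p$-adic field (\cite{Wei74}, Chapter XII). Its reduced norm is an anisotropic form of degree $13$ in $169$ variables. So the number of variables in Theorem \ref{thm:main} cannot be lowered for any $K$. In the proof, the extra variable is used through the inequality $13<170/13$.

\subsection{A form which needs a variable of weight two}

Let $Q$ and $C$ be a quadratic and a cubic form over $\Oo$ in $170$ variables, whose reductions define smooth projective hypersurfaces. Consider
\[
F=Q^2C^3+\pi F_1 ,
\]
where $F_1$ is a form of degree $13$ over $\Oo$. Every zero of $\overline F$ is singular. Moreover $\overline F$ does not vanish on any subspace of codimension at most $13$, because a subspace on which a smooth form of degree at least $2$ vanishes has codimension at least $n/2$. So in the standard model neither Case (a) nor the modification of Case (b) is available.

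Lemma \ref{lem:moves} b) introduces $z=\pi^{-1}Q$, and
\[
\pi^{-1}F=F_1+\pi z^2C^3 .
\]
The height drops by $\frac{170}{13}-\frac{13}{2}$, and the new reduction is the restriction of $\overline F_1$ to the quadric $\overline Q=0$.

\subsection{Higher degrees}\label{sec:limits}

Case (c) rests on the fact that every way of writing $13$ as a sum of composite numbers involves $4$. In degree $17$ the reduction may be the square of a quartic times the cube of a cubic, and one would have to introduce variables of weight at least three. This would call for an analogue of Corollary \ref{cor:ufd} for forms of higher degree, with a stability constant small enough to be paid for by one factor of $\pi$. We have not obtained such a result.

\end{document}
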